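\documentclass[11pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\title{The fundamental principle without loss of derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P(D)u=f$ be an arbitrary linear system with constant coefficients on a convex open set $\Omega\subset\R^n$. We prove that it has a solution in $H^s_\loc(\Omega)$ as soon as it has an $H^s$ solution near each point, and we describe the admissible $f$ by an explicit condition on Fourier transforms. We also represent the $H^s$ solutions of the homogeneous system by exponentials, with no loss. Finally we show that the optimal difference of regularity between $f$ and $u$ is attained, is rational, and depends neither on $\Omega$ nor on $s$. The proofs rest on a division theorem for entire functions whose constants do not depend on the coefficients of the system.
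\end{abstract}
\maketitle

\section{Introduction}
This article deals with the regularity of the solutions of overdetermined systems with constant coefficients. Let $\Omega$ be a convex open subset of $\R^n$, let $P$ be a $b\times a$ matrix of polynomials, and put $D=-i\partial$. We ask for which $f=(f_1,\dots,f_b)$ the system
\begin{equation}\label{eq0}
P(D)u=f
\end{equation}
has a solution $u=(u_1,\dots,u_a)$ in a prescribed Sobolev space $H^s_\loc(\Omega)$.

For one equation in one unknown, the answer goes back to Malgrange and H\"ormander. Given a polynomial $q$, or a vector of polynomials, set
$$\tilde q(\zeta)=\Big(\sum_\alpha|\partial^\alpha q(\zeta)|^2\Big)^{1/2}.$$
Let $B_{p,k}$ be the space of distributions such that $\|u\|_{p,k}=\|k\hat u\|_{L^p}$ is finite, where $1\le p<\infty$ and $k$ is a temperate weight. The space $H^s$ corresponds to $p=2$ and $k(\xi)=(1+|\xi|^2)^{s/2}$. Then \eqref{eq0} has a solution in $B^\loc_{p,k}(\Omega)$ if and only if $f\in B^\loc_{p,k/\tilde P}(\Omega)$ (see \cite[Section 10.6]{H2}). In particular, global solutions are as regular as local ones.

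For general systems, Ehrenpreis \cite{Ehr}, Malgrange \cite{Mal} and Palamodov \cite{Pal} proved that \eqref{eq0} can be solved in $C^\infty(\Omega)$ and in $\mathcal D'(\Omega)$ when $f$ satisfies the algebraic compatibility conditions. The fundamental principle of Ehrenpreis and Palamodov moreover writes the solutions of $P(D)u=0$ as superpositions of exponential solutions. Other proofs were given by H\"ormander \cite[Chapter VII]{H1} and Hansen \cite{Han}, and Berndtsson and Passare \cite{BP} found explicit formulas for complete intersections. These works rely on division and extension theorems for entire functions in which a factor $(1+|\zeta|)^N$ is lost. In Sobolev spaces, this costs a finite but unspecified number of derivatives.

Sharp results are known under additional assumptions on the symbol. Elliptic complexes gain the full order in the interior. Smith \cite{Smi} obtained the same gain, up to the boundary, for homogeneous systems without complex characteristics. On $\R^n$, the corresponding estimate modulo the kernel holds for homogeneous operators of constant rank (see Murat \cite{Mur}), and Guerra and Rai\c t\u a \cite{GR} showed that it holds for no other homogeneous operator. To our knowledge, the problem of removing the loss for arbitrary systems, that is, of extending to them the theorem for one equation, has remained open.

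\medskip
Here we solve this problem with no assumption on $P$. We denote by $\cP$ the ring of polynomials on $\C^n$, by $\cP_l$ the space of those of degree at most $l$, and by $M\subset\cP^a$ the module generated by the rows $P_1,\dots,P_b$ of $P$. We put $M_m=M\cap\cP^a_m$. We say that $f$ is \emph{compatible} if $\sum r_i(D)f_i=0$ whenever $\sum r_iP_i=0$. In that case
$$f_q=\sum r_i(D)f_i$$
depends only on $q=\sum r_iP_i\in M$. For $\chi\in C_c^\infty(\Omega)$ and $\xi\in\R^n$ we set
$$|f|_\chi(\xi)=\sup\big\{|\widehat{\chi f_q}(\xi)|\ :\ q\in M_m,\ \tilde q(\xi)\le1\big\}.$$

\begin{theorem}\label{main}
For all $n,a,d\ge1$ there is an integer $m\ge d$ with the following property. Let $P$ have $a$ columns and degree at most $d$, let $\Omega\subset\R^n$ be open and convex, let $1\le p<\infty$, and let $k$ be a temperate weight. For $f\in\mathcal D'(\Omega)^b$ the following are equivalent:
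\begin{enumerate}[(i)]
\item the system \eqref{eq0} has a solution in $B^\loc_{p,k}(\Omega)^a$;
\item it has a solution of class $B^\loc_{p,k}$ near each point of $\Omega$;
\item $f$ is compatible and $k\,|f|_\chi\in L^p(\R^n)$ for all $\chi\in C_c^\infty(\Omega)$.
\end{enumerate}
Suppose that they hold. If $U\Subset\Omega$ is open and convex and $\chi=1$ near $\overline U$, there is $u\in B_{p,k}^a$ which solves \eqref{eq0} in $U$ and satisfies
\begin{equation}\label{est}
\|u\|_{p,k}\le C\,\big\|k\,|f|_\chi\big\|_{L^p},
\end{equation}
where $C$ depends only on $n,a,d,p,k,U$ and $\chi$.
\end{theorem}

For one equation, $\widetilde{rP}$ is comparable to $\tilde r\tilde P$, so (iii) reduces to $f\in B^\loc_{p,k/\tilde P}$. The implication (ii)$\Rightarrow$(i) says that the first Cousin problem for solutions of $P(D)u=0$ is solvable without loss. For instance, if $\Omega$ is the union of two open sets, every $H^s_\loc$ solution on their intersection is the difference of $H^s_\loc$ solutions on the two sets.

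\medskip
The loss can be removed from the exponential representation as well. Let $\Lambda=\Z^n+i\Z^n$, and let $B_\lambda\subset\C^n$ be the closed ball of center $\lambda$ and radius $n+1$. A $\C^a$-valued measure $\mu$ on $B_\lambda$ is \emph{orthogonal to $M$} if $\int q\cdot d\mu=0$ for all $q\in M$. This means that $\int e^{ix\cdot\zeta}d\mu(\zeta)$ solves the homogeneous system. Such measures replace the Noetherian operators of the classical statement. When $n=a=1$, they act on entire functions as combinations of divided differences at the roots lying in $B_\lambda$. For a compact convex set $K\subset\R^n$, we put $H_K(\zeta)=\max_{x\in K}(-x\cdot\im\zeta)$.

\begin{theorem}\label{repr}
Let $u\in B^\loc_{p,k}(\Omega)^a$ satisfy $P(D)u=0$, and let $K\subset\Omega$ be compact and convex. There are measures $\mu_\lambda$ on $B_\lambda$, orthogonal to $M$, such that
\begin{equation}\label{series}
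u(x)=\sum_{\lambda\in\Lambda}\int e^{ix\cdot\zeta}\,d\mu_\lambda(\zeta)
\end{equation}
in the interior $K^\circ$ of $K$, and
\begin{equation}\label{coef}
\sum_{\lambda\in\Lambda}\big(k(\re\lambda)\,e^{H_K(\lambda)}\|\mu_\lambda\|\big)^p<\infty .
\end{equation}
Conversely, for any such measures satisfying \eqref{coef}, the series \eqref{series} converges in $B^\loc_{p,k}(K^\circ)^a$ to a solution.
\end{theorem}

When the only information on $f$ is its Sobolev class, the algebra of the system may force $u$ to be less regular than $f$. The two theorems above allow us to say exactly by how much. For $w\in\C^n$ and $R>0$, let $\sigma_R(w)$ be the infimum of the constants $C$ such that every $q\in M_m$ can be written on the open ball $B(w,R)\subset\C^n$ as
$$q=G_1P_1+\dots+G_bP_b,\qquad G\text{ holomorphic},\quad |G|\le C\,\tilde q(w).$$

\begin{theorem}\label{loss}
For each $P\ne0$ there is a rational number $\theta(P)$ such that, for every nonempty convex open set $\Omega$ and all $s,\theta\in\R$, the following are equivalent:
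\begin{enumerate}[(a)]
\item for every compatible $f\in H^{s+\theta}_\loc(\Omega)^b$, the system \eqref{eq0} has a solution in $H^s_\loc(\Omega)^a$;
\item for every $R>0$, $\sigma_R(\xi)=O(|\xi|^\theta)$ as $\xi\to\infty$ in $\R^n$;
\item $\theta\ge\theta(P)$.
\end{enumerate}
\end{theorem}

Take for example $P_1=\zeta_1\zeta_2-\zeta_3^2$ and $P_2=\zeta_1$. Neither equation loses anything on its own. The module $M$ contains $q=\zeta_3^2$, and $\tilde q(\xi)=2$ at $\xi=(0,T,0)$. At the nearby point $(1/T,T,1)$ we have $P_1=0$, $P_2=1/T$ and $q=1$, so that $G_2=T$ there. Hence $\theta(P)\ge1$. This is why (iii) has to involve $M_m$ and not only the given equations.

All three theorems concern interior regularity. We make no claim at the boundary of $\Omega$, where even $\dbar$ fails to gain the derivative that it gains inside.

\medskip
The proof goes as follows. We cut $f$ into pieces whose frequencies are concentrated near the points $\nu\in\Z^n$, as in Feichtinger's theory of modulation spaces (see \cite{Gch}). After multiplication by $e^{-i\nu\cdot x}$, each piece is a smooth, slowly varying right-hand side for the system $P(D+\nu)$, and losing derivatives on it is harmless. What we need is therefore the classical theory, with its loss, but with constants independent of $\nu$.

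For one equation this uniformity comes from the relative compactness of the polynomials $P(\cdot+\nu)/\tilde P(\nu)$, which is the basis of H\"ormander's localizations at infinity \cite[Section 10.2]{H2}. Tr\`eves \cite{Tre} and Mantlik \cite{Man} studied the dependence on parameters in that case. For a system, normalizing the generators is not enough, because they may acquire new relations in the limit. We take the limits in Grothendieck's Quot scheme instead. There a whole free resolution varies continuously, and Douady's stability argument for privileged neighborhoods \cite{Dou} gives uniform local division. The passage from local to global division follows the scheme of \cite[Section 7.6]{H1}.

\medskip
Section \ref{tools} collects the known results that we use. In Section \ref{resol} we build a compact family of resolutions, from which Section \ref{division} derives the uniform division theorem. Theorem \ref{main} is proved in Section \ref{proofmain}, and Theorems \ref{repr} and \ref{loss} in Section \ref{last}.

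\section{Notations and tools}\label{tools}
\subsection{Polynomials and weights}
We put $\jb\zeta=(1+|\zeta|^2)^{1/2}$. The notation $A\lesssim B$ stands for $A\le CB$. Up to Subsection \ref{subrepr} included, \emph{these constants depend on $M$ only through $n$, $a$ and $d$}. We call a submodule of $\cP^a$ \emph{admissible} if it is generated by elements of $\cP_d^a$.

The space $\cP_l^a$ carries the Hermitian norm $\|q\|=\tilde q(0)$. If $\tau_wq=q(\cdot+w)$, then $\|\tau_wq\|=\tilde q(w)$, and Taylor's formula gives
\begin{equation}\label{taylor}
\tilde q(\zeta+w)\lesssim\jb w^l\,\tilde q(\zeta),\qquad q\in\cP^a_l .
\end{equation}
If $M$ is admissible, so is $\tau_wM$, and $(\tau_wM)_m=\tau_w(M_m)$.

A temperate weight is a positive function such that $k(\xi+\eta)\le(1+C|\eta|)^\kappa k(\xi)$ for some $C$ and $\kappa$. We refer to \cite[Section 10.1]{H2} for the elementary properties of $B_{p,k}$. By Schur's test, the kernel $\jb{\xi-\lambda}^{-2n-1}$ defines a bounded operator between any two of the spaces $L^p(\R^n)$, $\ell^p(\Z^n)$ and $\ell^p(\Lambda)$.

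For a compactly supported distribution $\psi$, we set $\check\psi(\zeta)=\langle\psi,e^{ix\cdot\zeta}\rangle=\hat\psi(-\zeta)$. The transform of $q(-D)\psi$ is then $q\check\psi$. By the Paley--Wiener--Schwartz theorem, the transforms of the distributions supported in a compact convex set $K$ are the entire functions which are $O(\jb\zeta^Le^{H_K})$ for some $L$. If $\chi$ is smooth and supported in $K$, then for every $A$
\begin{equation}\label{pw}
|\hat\chi(\xi-\zeta)|\lesssim\jb{\xi-\zeta}^{-A}e^{H_K(\zeta)},\qquad\xi\in\R^n,\ \zeta\in\C^n .
\end{equation}

\subsection{Existence theorems}
A \emph{datum} for $M$ on an open set $V$ is a linear map $q\mapsto g_q$ from $M$ to $\mathcal D'(V)$ such that $g_{rq}=r(D)g_q$ for all $r\in\cP$. Data corresp ond exactly to compatible right-hand sides. The next theorem is due to Ehrenpreis, Malgrange and Palamodov (see \cite[Section 7.6]{H1}).

\begin{theorem}\label{emp}
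Let $V$ be open and convex. For every smooth datum $g$ on $V$, there is $h\in C^\infty(V)^a$ such that $q(D)h=g_q$ for all $q\in M$. Every smooth solution of the homogeneous system on $V$ is a limit in $C^\infty(V)^a$ of smooth solutions on $\R^n$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 4.4.2]{H1}}]\label{dbar}
Let $\phi$ be smooth and plurisubharmonic on $\C^n$, and let $\omega$ be a smooth $\dbar$-closed $(0,\ell)$-form, $\ell\ge1$, with $\int|\omega|^2e^{-\phi}<\infty$. There is a smooth form $v$ such that $\dbar v=\omega$ and
$$\int|v|^2\jb\zeta^{-4}e^{-\phi}\le\int|\omega|^2e^{-\phi}.$$
\end{theorem}

To get a smooth $v$, one takes the solution of least norm, which satisfies an elliptic system.

We denote by $\cO$ the sheaf of holomorphic functions. Its stalks are flat over $\cP$, and formal power series are faithfully flat over convergent ones. We also use the following case of Cartan's Theorem B. If $A$ is a holomorphic matrix on a ball and all the germs of a holomorphic map $F$ lie in the image of $A$, then $F=AG$ with $G$ holomorphic on that ball.

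\subsection{Families of sheaves}
We identify $\cP_l$ with the part of degree $l$ of $S=\C[\zeta_0,\dots,\zeta_n]$ by setting $\zeta_0=1$. In the next statement, (i) is Mumford's regularity theorem \cite{Mum}, (ii) follows from $m$-regularity by \cite{EG}, and (iii) is the projectivity of the Quot scheme \cite{Gro}. Proofs of (i) and (iii) can be found in \cite{Nit}.

\begin{theorem}\label{quot}
Let $\Phi$ be a polynomial, and let $\cK$ run over the coherent subsheaves of $\cO^a_{\mathbb P^n}$ with Hilbert polynomial $\Phi$. For all $m\ge m_0(n,a,\Phi)$:
\begin{enumerate}[(i)]
\item each $\cK$ is $m$-regular; in particular $W=H^0(\cK(m))$ generates $\cK(m)$, and $\dim H^0(\cK(l))=\Phi(l)$ for $l\ge m$;
\item the $S$-module $\bigoplus_{l\ge m}H^0(\cK(l))$ is generated by $W$, and its minimal free resolution is linear, that is, the $j$-th term is generated in degree $m+j$;
\item the spaces $W$ form a closed algebraic subset $\cW_\Phi$ of a Grassmannian of $\cP_m^a$.
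\end{enumerate}
\end{theorem}

The set $\cW_\Phi$ is invariant under invertible affine changes of the variable $\zeta$, since these extend to automorphisms of $\mathbb P^n$.

For a compact set $\Delta\subset\C^n$, let $\cB(\Delta)$ be the Banach space of continuous functions on $\Delta$ which are holomorphic in its interior. The following is Douady's theorem on privileged neighborhoods \cite[Section 7]{Dou}.

\begin{theorem}\label{priv}
Let $0\to\cO^{a_l}\to\dots\to\cO^{a_0}\to\cO^a$ be exact near $0\in\C^n$. There are arbitrarily small compact neighborhoods $\Delta$ of $0$ such that
$$0\to\cB(\Delta)^{a_l}\to\dots\to\cB(\Delta)^{a_0}\to\cB(\Delta)^a$$
is exact and all the images, including the last one, are closed and complemented.
\end{theorem}

\section{Construction of the resolutions}\label{resol}
We first choose $m$. An admissible module $M$ is generated by $b_0=\dim\cP_d^a$ elements of $\cP_d^a$. They define a morphism $\cO_{\mathbb P^n}(-d)^{b_0}\to\cO^a_{\mathbb P^n}$, whose image we call $\cK$. The cokernels of all such morphisms are the fibers of one coherent sheaf on the product of $\mathbb P^n$ with an affine space. By generic flatness and Noetherian induction, only finitely many Hilbert polynomials $\Phi$ occur for $\cK$.

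We fix $m\ge d$ such that Theorem \ref{quot} applies to all of them, and we let $\cW$ be the union of the corresponding sets $\cW_\Phi$. This set is compact and translation invariant, and it depends only on $n,a,d$. On the affine chart $\C^n$, the sheaf $\cK$ is the one associated with $M$. Hence:
\begin{equation}\label{gen}
\text{every admissible $M$ is generated by some $W\in\cW$, and $W\subset M_m$.}
\end{equation}

Let $W\in\cW$. We put $E_{-1}=\C^a$ and $E_0=W$, and we define $A_0(\zeta):E_0\to E_{-1}$ by $A_0(\zeta)q=q(\zeta)$. For $j\ge0$ we define inductively
$$E_{j+1}=\{e:\C^n\to E_j\text{ affine}\ :\ A_j(\zeta)e(\zeta)\equiv0\},\qquad A_{j+1}(\zeta)e=e(\zeta).$$
We write $E_j^W$ and $A_j^W$ when $W$ has to be specified. The space $E_j$ lies in $\cP_1^{\otimes j}\otimes\cP_m^a$, whose norm it inherits. Thus $\|A_j(\zeta)\|\lesssim\jb\zeta^m$.

\begin{lemma}\label{exact}
The spaces $E_j$ vanish for $j>n+1$, and the sequence of sheaves
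$$\cdots\longrightarrow\cO\otimes E_1\overset{A_1}\longrightarrow\cO\otimes E_0\overset{A_0}\longrightarrow\cO^a$$
is exact on $\C^n$. Near each $W_0\in\cW_\Phi$, the spaces $E_j^W$, $W\in\cW_\Phi$, have bases which are restrictions of holomorphic functions of $W$ defined near $W_0$ in the Grassmannian.
\end{lemma}
\begin{proof}
In a linear resolution, each module of relations is generated by the relations of degree one. So the minimal resolution of Theorem \ref{quot}(ii) has the terms $S(-m-j)\otimes E_j$, and its length is at most $n+1$. Setting $\zeta_0=1$ preserves the exactness of graded sequences, and $\cO$ is flat over $\cP$. This proves the first assertion.

Comparing Hilbert series, we get
$$\sum_{j\ge0}(-1)^j\dim E_j\;t^{m+j}=(1-t)^{n+1}\sum_{l\ge m}\Phi(l)t^l .$$
Hence $\dim E_j$ is constant on $\cW_\Phi$. By induction on $j$, the space $E_{j+1}^W$ is the kernel of a matrix which is holomorphic in $W$ and has constant rank on $\cW_\Phi$. Cramer's rule gives the bases.
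\end{proof}

We need a standard perturbation lemma.

\begin{lemma}\label{banach}
Let $X\overset{A}\to Y\overset{B}\to Z$ be an exact sequence of Banach spaces in which $B$ has closed range. There are $\varepsilon,C>0$ with the following property. If $B'A'=0$, $\|A'-A\|\le\varepsilon$ and $\|B'-B\|\le\varepsilon$, then every $z$ in the range of $B'$ has a preimage of norm at most $C\|z\|$.
\end{lemma}
\begin{proof}
By the open mapping theorem, there is $c$ such that each $y\in Y$ can be written $y=Ax+y_1$ with $\|y_1\|\le c\|By\|$ and $\|x\|\le c\|y\|$. If $B'y=z$, then $y-A'x=y_1+(A-A')x$ is another preimage of $z$, of norm at most $c\|z\|+2c\varepsilon\|y\|$. For $\varepsilon=1/(4c)$, the infimum $I$ of the norms of the preimages of $z$ therefore satisfies $I\le c\|z\|+I/2$. We can take $C=3c$.
\end{proof}

\begin{proposition}\label{local}
For every $R>0$ there is $\rho\in(0,R)$ such that the following holds for all $W\in\cW$, $0\le j\le n$ and $w\in\C^n$. Let $F:B(w,R)\to E_{j-1}$ be bounded and holomorphic, with germs in the image of $A_j$. Then $F=A_jG$ on $B(w,\rho)$, where $G$ is holomorphic and
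$$\sup|G|\lesssim\jb w^{2(m+n)}\sup|F|,$$
uniformly in $W$ and $w$.
\end{proposition}
\begin{proof}
Assume first that $w=0$. Let $W_0\in\cW_\Phi$, and let $\Delta\subset B(0,R)$ be given by Theorem \ref{priv} for the resolution attached to $W_0$. In the bases of Lemma \ref{exact}, the $A_j^W$ are operators between fixed powers of $\cB(\Delta)$. They depend continuously on $W$, and $A_j^WA_{j+1}^W=0$ for $W\in\cW_\Phi$. By Theorem B, the restriction of $F$ to $\Delta$ lies in the range of $A_j^W$.

For $W$ near $W_0$, Lemma \ref{banach} thus gives a solution on $\Delta$ with a uniform bound. Finitely many such neighborhoods cover $\cW$, and we choose $\rho$ so that $B(0,\rho)$ lies in all the corresponding sets $\Delta$.

Now let $w$ be arbitrary. Let $U_j$ be the action of $\tau_w$ on all the factors of $\cP_1^{\otimes j}\otimes\cP_m^a$, and let $U_{-1}$ be the identity. Thus $(U_je)(\zeta)=U_{j-1}e(\zeta+w)$. By induction, $U_j$ maps $E_j^W$ onto $E_j^{\tau_wW}$, and
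$$A_j^{\tau_wW}(\zeta)\,U_j=U_{j-1}\,A_j^W(\zeta+w).$$
We apply the first case to $\tau_wW\in\cW$ and to $U_{j-1}F(\cdot+w)$, and we transform the solution back by $U_j^{-1}$. This gives the result, because $\|U_j^{\pm1}\|\lesssim\jb w^{m+j}$ by \eqref{taylor}.
\end{proof}

\section{The division theorem}\label{division}
In this section $K\subset\R^n$ is compact and convex and $L\ge0$. The constants may depend on $K$ and $L$, but the exponents $N_0$ and $N_1$ depend only on $n,a,d$. The weight $\jb\zeta^Le^{H_K}$ varies by a bounded factor on balls of fixed radius. We first patch together local solutions.

\begin{proposition}\label{patch}
Let $W\in\cW$, $j\in\{-1,0\}$ and $R>0$. For each $w\in\C^n$, let $c_w:B(w,R)\to E_j$ be holomorphic with $|c_w|\le\jb\zeta^Le^{H_K}$. Assume that the germs of the differences $c_w-c_{w'}$ lie in the image of $A_{j+1}$. Then there is an entire map $G:\C^n\to E_j$ such that the germs of each $G-c_w$ lie in the image of $A_{j+1}$ and
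$$|G|\lesssim\jb\zeta^{L+N_1}e^{H_K}.$$
\end{proposition}
\begin{proof}
By an $\ell$-cochain of radius $R'$ we mean a family of holomorphic maps $c_{w_0\dots w_\ell}$ defined on the sets $\bigcap_iB(w_i,R')$. We denote by $\delta$ the \v Cech coboundary. Starting from $c^0=(c_w)$ and $R_0=R$, we construct for $\ell=1,\dots,n$ an $\ell$-cochain $c^\ell$ of radius $R_\ell$, with values in $E_{j+\ell}$, such that
$$A_{j+\ell}\,c^\ell=\delta c^{\ell-1},\qquad|c^\ell|\lesssim\jb\zeta^{L+2\ell(m+n)}e^{H_K}.$$

The germs of $\delta c^{\ell-1}$ lie in the image of $A_{j+\ell}$. For $\ell=1$ this is the assumption. For $\ell\ge2$ it follows from Lemma \ref{exact}, since $A_{j+\ell-1}\delta c^{\ell-1}=\delta\delta c^{\ell-2}=0$.

Let $\rho$ be given by Proposition \ref{local} for the radius $R_{\ell-1}/2$, and put $R_\ell=\min(\rho,R_{\ell-1}/4)$. If the balls $B(w_i,R_\ell)$, $0\le i\le\ell$, have a common point, then $(\delta c^{\ell-1})_{w_0\dots w_\ell}$ is defined on $B(w_0,R_{\ell-1}/2)$. Proposition \ref{local} then provides $c^\ell_{w_0\dots w_\ell}$.

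Let $(\pi_w)$ be a smooth partition of unity, indexed by a fine lattice and made of the translates of one function, with $\operatorname{supp}\pi_w\subset B(w,R_n)$. We set
$$\omega_\ell=\sum c^\ell_{w_0\dots w_\ell}\;\pi_{w_0}\,\dbar\pi_{w_1}\wedge\dots\wedge\dbar\pi_{w_\ell}.$$
These forms are smooth and satisfy the same bounds as the $c^\ell$. Since $\sum\pi_w=1$ and $\sum\dbar\pi_w=0$, the form built in the same way from $\delta c^\ell$ equals $\dbar\omega_\ell$. Therefore
$$\dbar\omega_\ell=A_{j+\ell+1}\,\omega_{\ell+1},\qquad0\le\ell<n .$$

We put $v_{n+1}=0$ and solve successively
$$\dbar v_\ell=\omega_\ell-A_{j+\ell+1}v_{\ell+1},\qquad\ell=n,\dots,1 .$$
For $\ell=n$ the right-hand side is closed because of its degree. For $\ell<n$ its $\dbar$ is $A_{j+\ell+1}A_{j+\ell+2}v_{\ell+2}=0$. At each step we apply Theorem \ref{dbar} with $\phi=2H+2(L+N)\log\jb\zeta$. Here $H$ is a convolution of $H_K$ with a mollifier, so that $H$ is smooth and convex and $H-H_K$ is bounded. The number $N$ increases by a fixed amount at each step.

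The same computation shows that $G=\omega_0-A_{j+1}v_1$ is entire. It satisfies $\int|G|^2\jb\zeta^{-2L-2N_1}e^{-2H_K}\lesssim1$ for a suitable $N_1$, and the mean value inequality gives the pointwise bound.

Finally, on $B(w,R)$ we have
$$G-c_w=\sum_{w'}\pi_{w'}(c_{w'}-c_w)-A_{j+1}v_1 .$$
So each germ of $G-c_w$ is the image under $A_{j+1}$ of a smooth germ. Keeping only the holomorphic monomials in the Taylor series, we see that it is the image of a formal power series. By faithful flatness, it is the image of a convergent one.
\end{proof}

For a fixed module, the next result is essentially \cite[Theorem 7.6.11]{H1}. The point is its uniformity.

\begin{theorem}\label{div}
Let $M$ be admissible, let $W$ be as in \eqref{gen}, and let $(q_i)$ be an orthonormal basis of $W$. Let $F:\C^n\to\C^a$ be entire, with germs in $\cO M$ and $|F|\le\jb\zeta^Le^{H_K}$. Then $F=\sum G_iq_i$, where the $G_i$ are entire and
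$$|G_i|\le C\jb\zeta^{L+N_0}e^{H_K},\qquad C=C(n,a,d,K,L).$$
\end{theorem}
\begin{proof}
Proposition \ref{local} with $R=1$ gives solutions of $A_0c_w=F$ on the balls $B(w,\rho)$, with $|c_w|\lesssim\jb\zeta^{L+2(m+n)}e^{H_K}$. Their differences lie in the kernel of $A_0$, which is the image of $A_1$. Proposition \ref{patch} with $j=0$ gives an entire map $G$ such that $A_0G=F$. The $G_i$ are its coordinates.
\end{proof}

\section{Proof of the main result}\label{proofmain}
By duality, Theorem \ref{div} yields a uniform version of Theorem \ref{emp}. We denote by $\|\cdot\|_{C^N(V)}$ the supremum over $V$ of the derivatives of order at most $N$.

\begin{proposition}\label{uniform}
Let $V$ be open and convex, $K\subset V$ compact and convex, and $L\in\N$. There is $N$ with the following property. Let $M$ be admissible, and let $g$ be a smooth datum for $M$ on $V$ such that $\|g_q\|_{C^N(V)}\le\beta\|q\|$ for all $q\in M_m$. Then there is $h\in H^L(\R^n)^a$ such that $q(D)h=g_q$ in $K^\circ$ for all $q\in M$, and $\|h\|_{H^L}\lesssim\beta$.
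\end{proposition}
\begin{proof}
Let $K'\subset V$ be a compact convex neighborhood of $K$, and let $(q_i)$ be as in Theorem \ref{div}. For a family $\psi=(\psi_i)$ of compactly supported distributions, put $T\psi=\sum q_i(-D)\psi_i$.

Suppose that $\psi_i\in C_c^\infty(K^\circ)$. Testing $T\psi$ on $e^{ix\cdot\zeta}$ times a cutoff function supported in $K'$, we get
$$\Big|\sum\check\psi_i\,q_i\Big|\lesssim\|T\psi\|_{H^{-L}}\,\jb\zeta^Le^{H_{K'}}.$$
Set $N=L+N_0+n$. By Theorem \ref{div} and the Paley--Wiener--Schwartz theorem, there are distributions $\gamma_i$ supported in $K'$ such that $T\gamma=T\psi$ and $\|\gamma_i\|_{H^{-N}}\lesssim\|T\psi\|_{H^{-L}}$.

Theorem \ref{emp} gives a smooth solution $h_0$ on $V$, with no estimate. We have
$$\sum\langle g_{q_i},\psi_i\rangle=\langle h_0,T\psi\rangle=\langle h_0,T\gamma\rangle=\sum\langle g_{q_i},\gamma_i\rangle ,$$
and the modulus of the last sum is $\lesssim\beta\|T\psi\|_{H^{-L}}$. By the Hahn--Banach theorem, there is $h$ with $\|h\|_{H^L}\lesssim\beta$ and $\langle h,T\psi\rangle=\sum\langle g_{q_i},\psi_i\rangle$ for all such $\psi$. Thus $q_i(D)h=g_{q_i}$ in $K^\circ$, and the $q_i$ generate $M$.
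\end{proof}

We now introduce the decomposition in frequency. Given $\varepsilon\in(0,1)$, choose a smooth function $\varphi$ supported in $\{|x|<\varepsilon\}$ with $\varphi(0)=(2\pi)^{-n}$. Put $\varphi_\nu=e^{i\nu\cdot x}\varphi$. By Poisson's formula, $\sum_{\nu\in\Z^n}\varphi_\nu$ is the Dirac mass at $0$. Hence, for every compactly supported distribution $v$,
\begin{equation}\label{decomp}
v=\sum_{\nu\in\Z^n}e^{i\nu\cdot x}\,\Pi_\nu v,\qquad\text{where}\quad\Pi_\nu v=e^{-i\nu\cdot x}(\varphi_\nu*v).
\end{equation}
The Fourier transform of $\Pi_\nu v$ is $\hat\varphi(\eta)\hat v(\nu+\eta)$. It follows that
\begin{equation}\label{commute}
\Pi_\nu\, r(D)=(\tau_\nu r)(D)\,\Pi_\nu,\qquad r\in\cP,
\end{equation}
and that, for all $N$ and $A$,
\begin{equation}\label{piece}
\|\Pi_\nu v\|_{C^N(\R^n)}\lesssim\int\jb{\xi-\nu}^{-A}\,|\hat v(\xi)|\,d\xi .
\end{equation}
The order $N$ affects only the constant in \eqref{piece}. This is what absorbs the loss in Proposition \ref{uniform}.

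\begin{proof}[Proof of Theorem \ref{main}]
Clearly (i) implies (ii).

Assume (ii). Then $f$ is compatible. By a partition of unity, it is enough to check (iii) when $f=P(D)v$ near $\operatorname{supp}\chi$, with $v$ of class $B^\loc_{p,k}$. The transposed Leibniz formula reads
$$\chi f_q=\chi\,q(D)v=\sum_\alpha\frac1{\alpha!}(\partial^\alpha q)(D)\big(v\,(-D)^\alpha\chi\big).$$
Hence $|f|_\chi\le\sum_{|\alpha|\le m}|\widehat{vD^\alpha\chi}|$, which gives (iii).

\medskip
Assume (iii). We first prove \eqref{est}. Let $U_t$ be the open $t$-neighborhood of $U$, and choose $\varepsilon\in(0,1)$ such that $\chi=1$ on $U_{3\varepsilon}$. We take $K=\overline{U_\varepsilon}$, $V=U_{2\varepsilon}$ and an integer $L\ge\kappa+2n+1$. Let $N$ be given by Proposition \ref{uniform}. For $\nu\in\Z^n$ and $q\in M$, put
$$g^\nu_{\tau_\nu q}=\Pi_\nu(\chi f_q)\quad\text{on }V .$$
By \eqref{commute} and the choice of $\varepsilon$, this is a smooth datum for the admissible module $\tau_\nu M$.

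If $q\in M_m$, the definition of $|f|_\chi$ and \eqref{taylor} give
$$|\widehat{\chi f_q}(\xi)|\le\tilde q(\xi)\,|f|_\chi(\xi)\lesssim\jb{\xi-\nu}^m\,\|\tau_\nu q\|\,|f|_\chi(\xi).$$
By \eqref{piece}, it follows that
$$\|g^\nu_{\tau_\nu q}\|_{C^N(V)}\lesssim\beta_\nu\|\tau_\nu q\|,\qquad\beta_\nu=\int\jb{\xi-\nu}^{-L}|f|_\chi(\xi)\,d\xi .$$
Since $k(\nu)\lesssim\jb{\xi-\nu}^\kappa k(\xi)$, Schur's test gives
\begin{equation}\label{beta}
\|(k(\nu)\beta_\nu)\|_{\ell^p}\lesssim\big\|k\,|f|_\chi\big\|_{L^p}.
\end{equation}

Proposition \ref{uniform} provides functions $h^\nu$ such that $(\tau_\nu q)(D)h^\nu=g^\nu_{\tau_\nu q}$ in $U$ for all $q\in M$, and $\|h^\nu\|_{H^L}\lesssim\beta_\nu$. The constant is independent of $\nu$. We set
$$u=\sum_{\nu\in\Z^n}e^{i\nu\cdot x}\chi h^\nu .$$
The derivatives of $\chi h^\nu$ up to order $L$ have $L^1$ norm $\lesssim\beta_\nu$. Therefore
$$k(\xi)\,|\widehat{\chi h^\nu}(\xi-\nu)|\lesssim\jb{\xi-\nu}^{-2n-1}k(\nu)\beta_\nu .$$
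By Schur's test and \eqref{beta}, the series converges in $B_{p,k}^a$ and \eqref{est} holds. For $q\in M$, \eqref{decomp} gives in $U$
$$q(D)u=\sum_\nu e^{i\nu\cdot x}(\tau_\nu q)(D)h^\nu=\sum_\nu e^{i\nu\cdot x}\,\Pi_\nu(\chi f_q)=f_q .$$
So $u$ solves \eqref{eq0} in $U$.

\medskip
It remains to deduce (i). Exhaust $\Omega$ by convex open sets $\Omega_1\Subset\Omega_2\Subset\cdots$, and take $\chi_j\in C_c^\infty(\Omega_{j+1})$ equal to $1$ on $\Omega_j$. Let $u_j\in B_{p,k}^a$ solve \eqref{eq0} in $\Omega_{j+2}$.

As $p<\infty$, the regularizations of $u_{j+1}-u_j$ converge to it in $B_{p,k}^a$. When the mollifier has small support, they are smooth solutions of the homogeneous system in $\Omega_{j+1}$. By Theorem \ref{emp}, there is thus a smooth homogeneous solution $e_j$ on $\R^n$ such that
$$\|\chi_i(u_{j+1}-u_j-e_j)\|_{p,k}\le2^{-j},\qquad i\le j .$$
The series $u_1+\sum_j(u_{j+1}-u_j-e_j)$ converges in $B^\loc_{p,k}(\Omega)^a$, and its sum solves \eqref{eq0}.
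\end{proof}

\section{Exponential representation and exact loss}\label{last}
We shall use the following remark several times. A function which is holomorphic near a closed ball is a uniform limit of polynomials on that ball. Multiplication by such a function therefore preserves the measures on the ball which are orthogonal to a given module.

\subsection{Exponential representation}\label{subrepr}
We begin again with a uniform statement for smooth solutions.

\begin{proposition}\label{unirepr}
Let $V$ be open and convex, $K\subset V$ compact and convex, and $L\in\N$. There is $N$ with the following property. Let $M$ be admissible, and let $h\in C^\infty(V)^a$ satisfy $q(D)h=0$ for all $q\in M$ and $\|h\|_{C^N(V)}<\infty$. Then $h=\sum_\lambda\int e^{ix\cdot\zeta}d\mu_\lambda$ in $K^\circ$, where $\mu_\lambda$ is a measure on $B_\lambda$ orthogonal to $M$ and
$$\sum_{\lambda\in\Lambda}\jb\lambda^Le^{H_K(\lambda)}\|\mu_\lambda\|\lesssim\|h\|_{C^N(V)} .$$
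\end{proposition}
\begin{proof}
Let $X_\lambda$ be the quotient of $C(B_\lambda)^a$ by the closure of $M$, with its norm multiplied by $\jb\lambda^{-L}e^{-H_K(\lambda)}$. Let $X$ be the $c_0$-sum of the $X_\lambda$. Its dual consists of the families of measures orthogonal to $M$, normed by the sum in the statement. For $\psi\in C_c^\infty(K^\circ)^a$, the restrictions of $\check\psi$ define an element $[\psi]\in X$, by \eqref{pw}. By the Hahn--Banach theorem, it suffices to show that $|\langle h,\psi\rangle|\lesssim\|h\|_{C^N(V)}$ whenever $\|[\psi]\|_X<1$.

In that case there are $q_\lambda\in M$ with $|\check\psi-q_\lambda|\le\jb\lambda^Le^{H_K(\lambda)}$ on $B_\lambda$. Each ball $B(w,1)$ lies in some $B_\lambda$, and we put $c_w=\check\psi-q_\lambda$. Proposition \ref{patch} with $j=-1$ gives an entire map $G$ such that $|G|\lesssim\jb\zeta^{L+N_1}e^{H_K}$ and the germs of $\check\psi-G$ lie in $\cO M$.

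We can write $G=\check\gamma$, where $\gamma$ is supported in $K$ and $\|\gamma\|_{H^{-N}}\lesssim1$ for $N=L+N_1+n$. By Theorem \ref{div}, $\psi-\gamma=\sum q_i(-D)\gamma_i$ for some distributions $\gamma_i$ supported in $K$. Hence $\langle h,\psi\rangle=\langle h,\gamma\rangle$, and the estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{repr}]
Choose a convex open set $V$ with $K\subset V\Subset\Omega$, a number $\varepsilon\in(0,1)$, and $\chi\in C_c^\infty(\Omega)$ equal to $1$ on the $\varepsilon$-neighborhood of $V$. Let $L\ge\kappa+2n+1$, and let $N$ be given by Proposition \ref{unirepr}.

By \eqref{commute}, the function $h^\nu=\Pi_\nu(\chi u)$ is annihilated by $\tau_\nu M$ in $V$. By \eqref{piece} and Schur's test, the numbers $\beta_\nu=\|h^\nu\|_{C^N(V)}$ satisfy $(k(\nu)\beta_\nu)\in\ell^p$. We apply Proposition \ref{unirepr} to $h^\nu$ and translate the resulting measures by $\nu$. This gives measures $\mu^\nu_\lambda$ on $B_\lambda$, orthogonal to $M$, such that
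$$e^{i\nu\cdot x}h^\nu=\sum_\lambda\int e^{ix\cdot\zeta}d\mu_\lambda^\nu\quad\text{in }K^\circ,\qquad e^{H_K(\lambda)}\|\mu^\nu_\lambda\|\lesssim\jb{\lambda-\nu}^{-L}\beta_\nu .$$
Put $\mu_\lambda=\sum_\nu\mu^\nu_\lambda$. Schur's test gives \eqref{coef}, even with $\sum_\nu\|\mu^\nu_\lambda\|$ in place of $\|\mu_\lambda\|$. By \eqref{pw}, the double series then converges absolutely against every test function in $K^\circ$. So \eqref{series} follows from \eqref{decomp}.

Conversely, let $u_\lambda$ be the term of index $\lambda$ in \eqref{series}, and let $\chi\in C_c^\infty(K^\circ)$. By \eqref{pw},
$$k(\xi)\,|\widehat{\chi u_\lambda}(\xi)|\lesssim\jb{\xi-\lambda}^{-2n-1}\,k(\re\lambda)\,e^{H_K(\lambda)}\|\mu_\lambda\| .$$
Schur's test and \eqref{coef} show that $\sum\chi u_\lambda$ converges in $B^a_{p,k}$.
\end{proof}

\subsection{The exact loss}
From now on $P\neq0$ is fixed, and the constants may depend on it. We write $rP=\sum r_iP_i$, and we let $Z=\{r\in\cP^b:rP=0\}$ be the module of relations. The compatible $f$ are exactly the solutions of the homogeneous system defined by $Z$.

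We use globally subanalytic functions, that is, functions definable in the structure $\R_{\rm an}$. This class contains the semialgebraic functions and the restrictions of analytic functions to compact semialgebraic sets. It is stable under composition and under finite-valued suprema over definable families.

We need the following fact \cite[Section 5]{DM}. If $F(t,T)>0$ is globally subanalytic, then for each $t$ we have
\begin{equation}\label{asym}
F(t,T)\sim c(t)\,T^{\theta(t)}\quad\text{as }T\to\infty,
\end{equation}
where $c(t)>0$ and $\theta(t)$ takes only finitely many values, all rational.

\begin{lemma}\label{suban}
There are $R_0>0$ and a globally subanalytic function $\sigma$ on $\C^n$ such that $\sigma_{n+2}\lesssim\sigma\lesssim\sigma_{R_0}$.
\end{lemma}
\begin{proof}
Choose $l$ such that every element of $M_m$ is of the form $rP$ with $r\in\cP_l^b$. Section \ref{resol}, applied to $Z$ with its own rank and degree, gives a generating space $W_Z$ which lies in a compact set $\cW_\Phi$. For $W\in\cW_\Phi$ and $r\in\cP_l^b$, let $\dist_R(W,r)$ be the infimum of $\sup|G|$ over the holomorphic maps $G$ on $B(0,R)$ such that the germs of $G-r$ lie in $\cO W$. We first construct $\rho>0$ and a globally subanalytic function $e$ such that
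\begin{equation}\label{proxy}
\dist_\rho(W,r)\lesssim e(W,r)\lesssim\dist_1(W,r).
\end{equation}

Fix $W_0\in\cW_\Phi$, and take $\Delta\subset B(0,1)$ as in Theorem \ref{priv}. As in Proposition \ref{local}, we view the $A_j^W$ as operators between powers of $\cB(\Delta)$. Let $X$ and $Y$ be closed complements of the ranges of $A_1^{W_0}$ and $A_0^{W_0}$ respectively. For $W$ near $W_0$, the map
$$X\oplus Y\to\cB(\Delta)^b,\qquad(x,y)\mapsto A_0^Wx+y,$$
is invertible. The $Y$-component $Q(W)$ of its inverse is holomorphic in $W$.

Surjectivity is an open condition, so $X$ and the range of $A_1^W$ still span the source of $A_0^W$. For $W\in\cW_\Phi$ near $W_0$, the range of $A_0^W$ is therefore $A_0^WX$, which is the kernel of the projection $Q(W)$. Thus $\|Q(W)r\|$ is comparable to the distance from $r$ to this range. If $B(0,\rho)\subset\Delta$, this distance is at least $\dist_\rho(W,r)$. By Theorem B, it is at most $\dist_1(W,r)$.

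Now fix also $r_0$ with $\|r_0\|=1$. The functions $y^*(Q(W)r)$, $y^*\in Y^*$, are holomorphic on a fixed neighborhood of $(W_0,r_0)$. The ideal generated by their germs at that point is generated by finitely many of them, say $\psi_1,\dots,\psi_J$. By Cartan's theorem on division with bounds \cite[Chapter II, Section D]{GuR}, there is a smaller neighborhood on which each of these functions is a combination of the $\psi_i$ with coefficients $O(\|y^*\|)$. On that neighborhood, $\|Q(W)r\|$ is comparable to $\sum|\psi_i(W,r)|$.

We cover the compact set $\cW_\Phi\times\{\|r\|=1\}$ by finitely many closed coordinate polydiscs contained in such neighborhoods. At each point we let $e=\sum|\psi_i|$ for the first polydisc containing it, and we extend $e$ by homogeneity in $r$. This gives \eqref{proxy}.

Finally, put $R_0=(n+2)/\rho$ and $T_w(\zeta)=w+R_0\zeta$. The space $W_Z\circ T_w$ belongs to $\cW_\Phi$ and depends semialgebraically on $w$. We set
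$$\sigma(w)=\sup\big\{e(W_Z\circ T_w,\,r\circ T_w)\ :\ r\in\cP_l^b,\ rP\in M_m,\ \widetilde{rP}(w)\le1\big\}.$$
By flatness, a holomorphic map $G$ satisfies $GP=rP$ if and only if the germs of $G-r$ lie in $\cO Z$. Hence the lemma follows from \eqref{proxy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loss}]
The functions $\sigma_R$ are positive because $M_m\ne0$. They are locally bounded, as one sees by choosing $r$ linearly in terms of $q=rP$. The same is therefore true of $\sigma$. We apply \eqref{asym} to
$$F(t,T)=\sup\{\sigma(w)\ :\ |\im w|\le t,\ |\re w|=T\},\qquad t\ge0,$$
and we define $\theta(P)$ as the largest of the exponents $\theta(t)$. The function
$$t\mapsto\sup_{|\im w|\le t}\sigma(w)\jb{\re w}^{-\theta(P)}$$
is then finite, nondecreasing and globally subanalytic. So it grows at most polynomially, and for some $N$
\begin{equation}\label{growth}
\sigma_{n+2}(w)\lesssim\jb{\re w}^{\theta(P)}\jb{\im w}^N,\qquad w\in\C^n .
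\end{equation}

\medskip
(b)$\Rightarrow$(c). If $|\im w|\le t$, then $B(w,R_0)\subset B(\re w,R_0+t)$. With \eqref{taylor} and Lemma \ref{suban}, this gives $\sigma(w)\le C_t\,\sigma_{R_0+t}(\re w)$. Hence $\theta(t)\le\theta$ for all $t$.

\medskip
(c)$\Rightarrow$(a). Let $f\in H^{s+\theta}_\loc(\Omega)^b$ be compatible, let $\chi\in C_c^\infty(\Omega)$, and choose a compact convex set $K\subset\Omega$ with $\operatorname{supp}\chi\subset K^\circ$. Theorem \ref{repr}, applied to the module $Z$, represents $f$ by measures $\mu_\lambda$ orthogonal to $Z$. For $q=rP\in M_m$ we get
$$\widehat{\chi f_q}(\xi)=\sum_\lambda\int\hat\chi(\xi-\zeta)\;r(\zeta)\cdot d\mu_\lambda(\zeta).$$
By Theorem B and the remark opening this section, we may replace $r$ in the term of index $\lambda$ by any holomorphic solution of $GP=q$ on $B(\lambda,n+2)$. We choose one with $|G|\le2\sigma_{n+2}(\lambda)\tilde q(\lambda)$. Then \eqref{taylor}, \eqref{pw} and \eqref{growth} give
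$$\jb\xi^s\,|f|_\chi(\xi)\lesssim\sum_\lambda\jb{\xi-\lambda}^{-2n-1}\jb{\re\lambda}^{s+\theta}e^{H_K(\lambda)}\|\mu_\lambda\| .$$
The right-hand side is in $L^2(\R^n)$ by \eqref{coef} and Schur's test. Theorem \ref{main} now gives (a).

\medskip
(a)$\Rightarrow$(b). Fix $R>0$. Choose $\psi\in C_c^\infty(\Omega)$ so close to a Dirac mass that $\check\psi$ has no zero on $\overline B(0,R)$, and take $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $\operatorname{supp}\psi$.

The pairs $(u,f)\in H^s_\loc(\Omega)^a\times H^{s+\theta}_\loc(\Omega)^b$ with $P(D)u=f$ form a Fr\'echet space. By (a), it projects onto the Fr\'echet space of compatible $f$. The open mapping theorem gives $\chi_1\in C_c^\infty(\Omega)$ and $C$ such that every compatible $f$ with $\|\chi_1f\|_{H^{s+\theta}}\le1$ has a solution with $\|\chi u\|_{H^s}\le C$.

Let $\xi\in\R^n$, and let $\mu$ be a measure on $\overline B(\xi,R)$, orthogonal to $Z$, with $\|\mu\|\le1$. The function
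$$f(x)=\int\frac{e^{ix\cdot\zeta}}{\check\psi(\zeta-\xi)}\,d\mu(\zeta)$$
is compatible, and $\|\chi_1f\|_{H^{s+\theta}}\lesssim\jb\xi^{s+\theta}$ uniformly in $\xi$ and $\mu$. So there is a solution $u$ with $\|\chi u\|_{H^s}\lesssim\jb\xi^{s+\theta}$. For $q=rP\in M_m$ we have
$$\int r\cdot d\mu=\langle f_q,\psi e^{-ix\cdot\xi}\rangle=\langle\chi u,\;e^{-ix\cdot\xi}q(\xi-D)\psi\rangle .$$
The $H^{-s}$ norm of the last test function is $\lesssim\jb\xi^{-s}\tilde q(\xi)$. Hence $|\int r\cdot d\mu|\lesssim\jb\xi^\theta\tilde q(\xi)$.

By the Hahn--Banach theorem, the distance from $r$ to $Z$ in $C(\overline B(\xi,R))^b$ satisfies the same bound. Since $(r-z)P=q$ for all $z\in Z$, this means that $\sigma_R(\xi)\lesssim\jb\xi^\theta$.
\end{proof}

\end{document}
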